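\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\N}{\mathbb{N}}

\begin{document}
\title{First-order definability of regular functions\\ over finite and infinite words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
\noindent
A function on finite and infinite words is regular if it is given by a monadic second-order transduction. We show that a regular function is definable in first-order logic if and only if pumping its input pumps its output, with no dependence on the exponent modulo any number. This condition refers to the function alone, and we show that it is decidable. Thus the classical effective characterization of first-order logic extends from languages to functions. Decidability was previously known for rational functions and for functions which come with origin information.
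\end{abstract}

\section{Introduction}

A regular language of finite words is first-order definable exactly if its syntactic monoid is aperiodic. This is due to Sch\"utzenberger~\cite{sch} and to McNaughton and Papert~\cite{mp}. Thomas~\cite{tho} and Perrin~\cite{per} extended it to infinite words. The same scheme works for fragments. Diekert and Kufleitner~\cite{dk} treat finite and infinite words together and describe $\Sigma_2$, $\FO^2$, and $\Delta_2$ by combining the syntactic monoid with topology. In all these results, decidability comes from a canonical finite object attached to the language.

We consider the definability problem for functions. The counterpart of the regular languages is the class of \emph{regular functions}. They can be given by monadic second-order transductions, by two-way transducers, or by streaming transducers~\cite{eh,ac,aft}. First-order transductions correspond to the aperiodic machines of either kind~\cite{fkt,cd,dkt}. This does not decide definability, because no canonical machine is available. A transducer may use groups in an essential way while a quite different transducer computes the same function without them.

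Several cases have been settled. Boja\'nczyk~\cite{boj} solved the problem under origin semantics, where every output letter has to keep the input position which produced it. Filiot, Gauwin, and Lhote~\cite{fgl} solved it for rational functions and order-preserving transductions, and together with Muscholl they covered infinite words~\cite{fglm}. Colcombet, Dou\'eneau-Tabot, and Lopez~\cite{cdl} solved the analogous problem for integer-valued functions. The general problem is raised in~\cite{boj}, see also the survey~\cite{mup}. To our knowledge it has remained open, even for finite words.

Our main result, Theorem~\ref{thm:main}, solves it for finite and infinite words. For finite words the criterion reads as follows. A regular function $f$ is first-order definable if and only if for all $u,v,w$ there are words $x_i,y_i$ and a number $n_0$ such that
\[
  f(uv^nw)=x_0\,y_1^{\,n-n_0}\,x_1\cdots y_m^{\,n-n_0}\,x_m \qquad\text{for all } n\ge n_0 .
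\]
For infinite words one also pumps inside the period. The criterion is an analogue for words of the ultimately polynomial behavior in~\cite{cdl}.

We do not construct a canonical machine. Instead we remove the groups from the \emph{input}, one $\mathcal J$-class at a time, by inserting short loops. These insertions damage the output. The criterion lets us compute, by extrapolation, where an output letter would have been without them, and a first-order test discards the letters for which this computation is unreliable. This yields first-order names for all output positions with a non-periodic neighborhood. The periodic factors between them are filled in by counting.

Two tools are variants of known results, and we prove the forms we need. Lemma~\ref{lem:pump} is the pumping lemma for two-way transducers~\cite{roz,bgmp}. Lemma~\ref{lem:dim} is a first-order version of dimension reduction~\cite{bojg,gln}. The idea of comparing two transducers only at non-periodic places of the output also appears in~\cite{fjlw}.

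\section{Preliminaries}\label{sec:pre}

\paragraph{Words}
The input alphabet is $\Gamma$, the output alphabet is $\Delta$, and $\Gamma^\infty=\Gamma^*\cup\Gamma^\omega$. A \emph{lasso} is a finite or ultimately periodic word. The \emph{offset} of a position is the number of positions before it. We use the theorem of Fine and Wilf: a word of length at least $q+q'$ with periods $q$ and $q'$ has period $\gcd(q,q')$.

\paragraph{Logic and types}
We write $\MSO$ and $\FO$ for monadic second-order and first-order logic with the order predicate. The languages they define are called \emph{regular} and \emph{star-free}. A regular language containing all lassos contains all words, and validity of $\MSO$ sentences is decidable. Values of free variables are coded in the letters and called \emph{parameters}. A \emph{tagged tuple} is a tuple of positions together with an element of a fixed finite set. A function with finite range is definable if all its fibers are.

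The \emph{type} of a word is the set of sentences of a given quantifier rank which it satisfies. There are finitely many types, and they can be computed. The type of a finite or infinite product is determined by the types of its factors. In particular, the types of finite words form a monoid. For $\FO$-types this monoid is aperiodic. For a suitable rank, the truth of a formula at given positions depends only on the letters at these positions and on the types of the factors before, between, and after them. We refer to this as \emph{composition}, and we always take the rank large enough for the formulas at hand.

We use two classical facts. A regular language of finite words with an aperiodic syntactic monoid is star-free. For $\FO$-types $s,e$ with $se=s$ and $e^2=e$, the language $[s][e]^\omega$ is star-free, where $[s]$ is the set of words of type $s$. See~\cite{pp} for these facts and for Green's relations.

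\paragraph{States and cycles}
The \emph{state} of a boundary between letters is the pair of types of the two parts of the word. A word thereby becomes a path in a finite graph whose edges are triples (state, letter, state). The label of a cycle in this graph can be inserted at any boundary carrying the initial state of the cycle. The old boundaries keep their states, and the new ones receive the states of the cycle. Every finite path decomposes into simple cycles and one simple path.

\paragraph{Transductions}
An \emph{$\MSO$ transduction} with $k$ copies consists of formulas which do three things on every input $\alpha\in\Gamma^\infty$. They select a set of pairs (position, copy), called \emph{nodes}. They label the nodes with letters of $\Delta$. And they order the nodes linearly, with order type at most $\omega$. The resulting word is $f(\alpha)\in\Delta^\infty$, and such a function $f$ is called \emph{regular}. It is \emph{$\FO$-definable} if it is given by a transduction whose formulas are first-order. The input position of a node $z$ is its \emph{origin}, and $|z|$ is its offset in the output.

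\paragraph{Affine functions}
A sequence of words $\beta_n$ is \emph{affine} if there are a number $n_0$ and a finite or infinite product such that
\[
  \beta_n=x_0\,y_1^{\,n-n_0}\,x_1\,y_2^{\,n-n_0}\,x_2\cdots\qquad\text{for all } n\ge n_0 .
\]
All $x_i,y_i$ are finite, except that the last factor of a finite product may be infinite. A function $f$ is \emph{affine} if the sequences
\[
  f(uv^n\alpha)\qquad\text{and}\qquad f\big(u(v^nw)^\omega\big)
\]
are affine for all $u,w\in\Gamma^*$, all $v\in\Gamma^+$, and all lassos $\alpha$.

\begin{example}
Consider the transduction which, on a finite input, first writes $b$ for every odd position and then writes $b$ for every even position. It computes $a^n\mapsto b^n$. This function is $\FO$-definable, but not with the given origins. The function $a^n\mapsto b^{\lfloor n/2\rfloor}$ is not affine, although preimages of star-free languages under it are star-free. Finally, let $f$ output $b$ if infinitely many maximal blocks of $a$'s have odd length, and nothing otherwise. Then the sequences of the first kind are affine, but $f((a^nc)^\omega)$ is not.
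\end{example}

\section{Linear functions}\label{sec:lin}

Consider words with parameters. Suppose that every position has an $\FO$-definable \emph{weight} from a fixed finite set of rationals, and that in the words under consideration almost all weights are zero. The sum of the weights is called an \emph{$\FO$-linear} function. Rational linear combinations of such functions are again $\FO$-linear.

\begin{lemma}\label{lem:lin}
Let $\varphi$ be $\FO$-linear on a regular set $Z$ of words with parameters.
\begin{enumerate}
\item If $\varphi\ge0$ on $Z$, then some $\FO$ formula holds on $Z$ and implies $\varphi\ge0$. The same is true for $\varphi=0$.
\item If $Z$ is star-free and $\varphi$ takes values in $\N$ on $Z$, then there is an $\FO$-definable set of tagged positions which has exactly $\varphi$ elements for every word in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ on $Z$. The weight of a position depends only on its edge in the state graph. No cycle occurring in a word of $Z$ has negative weight, since it could be inserted repeatedly. Hence there is a constant $C$ such that all intervals in words of $Z$ have weight at least $-C$.

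For a constant $c$, consider the finite sequences of weights with all interval sums at least $-C$ and with total at least $c$. This language is regular: bounded counters suffice, because a partial sum above $c+C$ cannot fall below $c$ again. It is aperiodic, because for $xy^nz$ the total and the least interval sum are each eventually constant or tend to $\pm\infty$. So it is star-free. Applying it with $c=0$ to the prefix up to the last nonzero weight proves the first claim. For $\varphi=0$ use both $\varphi$ and $-\varphi$.

For the second assertion use $\FO$-types. Let $s_i$ be the weight of the prefix of length $i$, and let $m_i=\max_{j\le i}s_j$. If two words of $Z$ have boundaries in the same state, their left parts can be exchanged. All totals are integers, so the state determines $s_i$ modulo $1$. By the previous paragraph, $m_i-s_i\in[0,C]$ is $\FO$-definable. Hence we can put $\lfloor m_i\rfloor-\lfloor m_{i-1}\rfloor$ tagged elements on the $i$-th position. Their number is $\varphi+\lfloor m_i-s_i\rfloor$, where $i$ is the last position of nonzero weight. Remove the last $\lfloor m_i-s_i\rfloor$ of them.
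\end{proof}

\begin{lemma}\label{lem:dim}
Let $X$ be an $\FO$-definable set of tagged tuples, and let $\varphi$ be $\FO$-linear on $X$. Suppose that in every word the elements $x\in X$ can be given distinct numbers in $\N$, the number of $x$ being at most $\varphi(x)$. Then there is an $\FO$-definable injection from $X$ into tagged positions.
\end{lemma}

\begin{proof}
We may split $X$ into finitely many definable parts. So assume that the tag is fixed and the tuples satisfy $x_1<\dots<x_d$. Assume also that cutting the word just before each $x_i$ yields fixed $\FO$-types $t_0,\dots,t_d$, and that these types imply membership in $X$. Call $i$ \emph{free} if some nonempty word $v_i$ has a type $s$ with $t_{i-1}s=t_{i-1}$ and $st_i=t_i$.

Let $d\ge2$ and suppose that all $i$ are free. Take a word with a tuple in $X$ and insert $v_i^n$ before each $x_i$. The result has at least $(n+1)^d$ tuples in $X$, and $\varphi=O(n)$ on these tuples, since the weights on the original last part take only finitely many forms. This is impossible. So some $i$ is not free. Then $x_i$ is determined by the other components, because the factor between two choices would show that $i$ is free. Drop $x_i$ and continue by induction.
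\end{proof}

\section{Pumping and rigid positions}\label{sec:pump}

A \emph{pattern} is a finite or infinite word over $\Gamma$ and finitely many extra letters $[v]$ with $v\in\Gamma^+$. The occurrences of extra letters are its \emph{sites}. Given an exponent $n_j$ for every site $j$, the word $w[n]$ arises from the pattern $w$ by replacing the letter $[v]$ at site $j$ with $v^{n_j}$. If $n$ is a number, all exponents equal $n$.

\begin{lemma}\label{lem:pump}
Let a transduction with $k$ copies define $f$. Suppose that $v^r$ and $v^{r+1}$ have the same type for all extra letters $[v]$, where $r\ge 1$, and put $n_0=6r+6$. For every pattern $w$ there is a factorization
\[
  f(w[n])=x_0\,y_1^{\,n_{j_1}-n_0}\,x_1\,y_2^{\,n_{j_2}-n_0}\,x_2\cdots
\]
which is valid whenever all exponents are at least $2n_0$. Call the powers the \emph{zones}. They have the following properties.
\begin{enumerate}
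\item If site $j_i$ carries $[v]$, then $|y_i|\le k|v|$.
\item The nodes of the $x_i$ originate outside the sites or in the first or last $n_0$ copies at a site. They are the same for all $n$.
\item A copy of $v$ with at least $n_0+l$ copies on either side contributes $|y_i|$ nodes to each zone of its site. These nodes are at least $l$ periods away from the ends of the zone.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a site with word $v$ and exponent $n$. Call a copy of $v$ \emph{inner} if it has at least $r$ copies on either side. By composition all inner copies carry the same labeled nodes. Write them as $(a,i)$, where $i$ is the number of the copy and $a$ ranges over a set $X$ of size at most $k|v|$. The order of $(a,i)$ and $(b,i')$ depends only on $a$, $b$, and $i'-i$. It is constant for $i'-i>r$ and for $i'-i<-r$. We obtain a linear order on $X\times\mathbb Z$ which is invariant under translation.

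For each $a$ the sequence $(a,i)$ is monotone. Say it increases, the other case being symmetric. Let $G$ be the half-open interval from $(a,0)$ to $(a,1)$. Its translates are disjoint and consecutive, and they all spell the same word $y$. So $G$ contains at most one element $(b,i')$ for each $b$. Such an element compares differently with $(a,0)$ and $(a,1)$, which gives $|i'|\le r+1$. The $b$'s occurring in $G$ form the \emph{class} of $a$, and the classes partition $X$.

Choose one $a$ in each class. The translates $G+i$ with $3r+3<i\le n-3r-3$ consist of nodes of inner copies. A node from outside the inner copies compares in the same way with all $(a,i)$ for $3r+3<i\le n-3r-2$. Hence these translates form a factor $y^{n-n_0}$ of the output, and this is a zone. Assertions 1 and 3 follow.

Every other node lies outside the sites or in the first or last $4r+4$ copies at a site. At least $r$ copies separate these two ends. By composition, the labels of these nodes, their order, and the places of the zones among them do not depend on the exponents.
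\end{proof}

From now on we fix an $\MSO$ transduction $T$ with $k$ copies which defines $f$. We take $\MSO$-types of a rank which determines nodes, labels, order, successor, and being the first or last node. We use the following notation.
\begin{itemize}
\item $M$ is the monoid of types of finite words, and $\mu$ maps a word to its type. Only the empty word has type $1$. The number of types of finite and infinite words is $Q$.
\item $p\ge1$ is such that $s^p$ is idempotent for all $s\in M$.
\item For each $s\ne1$ we fix a word $c_s$ of type $s$, and $\ell$ is the greatest length of these words.
\item $P=3kp\ell\,Q^4$ and $N=p(4P+25)$.
\end{itemize}

The \emph{window} of a position with offset $t$ consists of the letters at offsets $t-P,\dots,t+P$, with blanks for missing positions. The position is \emph{rigid} if its window contains a blank or has no period in $\{1,\dots,P\}$. Note that
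\begin{equation}\label{eq:rigid}
\text{distinct rigid positions with equal windows have distance greater than $P$.}
\end{equation}
By composition, the window of a node is determined by the letters at the origins of the nodes in it and the types of the remaining factors.

In the rest of the paper, all sites carry words $c=c_s$. We write $c^n=c^{\,n\bmod p}(c^p)^{\lfloor n/p\rfloor}$ and call the copies of $c^p$ \emph{blocks}. A block is \emph{central} if it has at least $2P+12$ blocks on either side. A site with exponent at least $N$ has a central block.

\begin{lemma}\label{lem:ident}
Let all exponents be at least $N$.
\begin{enumerate}
\item No node in the window of a rigid node of $f(w[n])$ originates in a central block.
\item If $n_j\equiv n_j'\pmod p$ for all $j$, then $f(w[n])$ and $f(w[n'])$ have the same rigid nodes, in the same order and with the same windows. Here blocks are counted from the nearer end of their site.
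\item For a rigid node $z$, all central blocks of site $j$ carry the same number $a_j(z)$ of nodes preceding $z$. This number is zero for almost all $j$, and it is the same for $n$ and $n'$. Passing from $n$ to $n'$ raises $|z|$ by $\sum_j a_j(z)(n_j'-n_j)/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pump} to the blocks, with $r=1$. The zones have periods of length at most $kp\ell\le P$. A node of a central block has at least $2P$ letters of its zone on either side, so no position within distance $P$ of it is rigid. Adding a central block inserts one period into the middle of each zone of its site. This creates and destroys no rigid position and changes no window of one. A rigid node is shifted by the total length of the periods inserted before it, which is $a_j(z)$.
\end{proof}

We call the numbers $a_j(z)$ the \emph{slopes} of $z$. The \emph{reduced offset} of a rigid node of $f(w[n])$ is
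\[
  \rho(z)=|z|-\sum_j \frac{n_j}{p}\,a_j(z).
\]
It is the offset extrapolated to exponent zero, and it is invariant under the identification in Lemma~\ref{lem:ident}.

\section{Changing the exponents by one}\label{sec:stable}

Lemma~\ref{lem:ident} holds for every regular function. Affinity allows us to leave the residue class. This section is the only place where it is used as a hypothesis.

\begin{lemma}\label{lem:index}
Let $f$ be affine and let the pattern $w$ be a lasso. Then $f(w[N])$ and $f(w[N+1])$ have the same number of rigid nodes. Their $i$-th rigid nodes have the same window, the same slopes, and the same reduced offset.
\end{lemma}

\begin{proof}
Write $w=u$ or $w=uv^\omega$. Give each site of $u$ its own exponent, and give each site of $v$ an exponent shared by all its repetitions. This makes finitely many variables, which range over the integers from $N$ on. Fix $i$. We claim that existence and window of the $i$-th rigid position do not depend on the variables, and that its offset is an affine function of them.

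First vary a single variable $n$. For large $n$ the output is $x_0y_1^{n-n_0}x_1\cdots$. If $y_l$ is a power of a word of length at most $P$, then lengthening $y_l^{n-n_0}$ only shifts the later rigid positions. Suppose that $y_l$ is the first word not of this kind. Then $y_l^\omega$ has infinitely many rigid positions, by the theorem of Fine and Wilf. So for large $n$ the $i$-th rigid position either precedes the factor $y_l^{n-n_0}$ or lies in it at a fixed distance from its beginning. In all cases the claim holds for large $n$. By Lemma~\ref{lem:ident} it also holds on each residue class modulo $p$, from $N$ on. Therefore it holds for all $n\ge N$.

Thus the offset is affine in each variable separately, and so it is a polynomial. By Lemma~\ref{lem:ident} it agrees with an affine function when all variables are multiples of $p$. This proves the claim.

Let $z$ and $z'$ be the two $i$-th rigid nodes. Any given site can be moved into $u$. Then $a_j(z)$ and $a_j(z')$ both equal $p$ times the coefficient of its variable. Passing from $N$ to $N+p$ raises the offset by $\sum_j a_j(z)$, so $|z'|=|z|+\frac1p\sum_j a_j(z)$. Hence $\rho(z')=\rho(z)$.
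\end{proof}

Next we show that this correspondence is definable. Let $z$ be a rigid node of $f(w[N])$ and $z'$ a rigid node of $f(w[N+1])$. For a position $x$ of the pattern $w$, let $b_x(z)$ be the number of nodes which precede $z$ and originate in the factor replacing $x$. Define $b_x(z')$ in the same way, and put
\[
  \delta(x)=b_x(z')-b_x(z)-a_x(z)/p ,
\]
where $a_x(z)=0$ if $x$ is not a site. If $z$ and $z'$ have the same slopes, then $\sum_x\delta(x)=\rho(z')-\rho(z)$.

Let $C=(4P+3)P+(4P+2)k(N+1)\ell$. We call $z$ and $z'$ \emph{partners} if
\begin{itemize}
\item they have the same window and the same slopes,
\item $\sum_x\delta(x)=0$, and
\item the sum of $\delta$ over every interval lies in $[-C,C]$.
\end{itemize}
Nodes of both outputs are tagged positions of $w$, and bounded sums can be checked by an automaton. Hence partnership is $\MSO$-definable in $w$. The transduction $T$ is \emph{stable} if, for every pattern $w$, partnership is a bijection between the rigid nodes of $f(w[N])$ and those of $f(w[N+1])$. Stability is the validity of an $\MSO$ sentence which can be computed from $T$.

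\begin{proposition}\label{prop:stable}
If $f$ is affine, then $T$ is stable.
\end{proposition}

\begin{proof}
It suffices to check the sentence on lassos $w$. A node has at most one partner, because its offset and slopes determine the offset of the partner. Let $z,z'$ correspond as in Lemma~\ref{lem:index}. Only the bound on the interval sums remains to be shown.

Mark the positions of $w$ whose factors contain an origin of a node in the window of $z$ or of $z'$. There are at most $4P+2$ marks, and each satisfies $|\delta(x)|\le k(N+1)\ell$. At an unmarked site, every block except the first and the last contributes $a_x(z)=a_x(z')$ to $b_x(z)$ and to $b_x(z')$, respectively. Hence $|\delta(x)|\le3kp\ell$ for every unmarked $x$.

Consider a maximal unmarked factor of $w$. As the state of a boundary in it, take the types of the two parts of this factor, both for exponent $N$ and for exponent $N+1$. There are at most $Q^4$ states. By composition, $\delta(x)$ depends only on the edge at $x$. So a simple cycle or path has weight at most $P$ in absolute value.

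Suppose that a simple cycle occurring in the decomposition of an interval has weight $d\ne0$. Insert it once. The new pattern is a lasso, and the types of all maximal unmarked factors are unchanged. So $z$ and $z'$ keep their windows, and now $\sum_x\delta(x)=d$. By Lemma~\ref{lem:index} for the new pattern, there is a node with the window of $z$ at offset $|z|+\frac1p\sum_ja_j(z)$ in the output for exponent $N+1$. Its distance from $z'$ is $|d|\le P$. This contradicts~\eqref{eq:rigid}.

Thus all these cycles have weight zero, and every unmarked interval has weight at most $P$ in absolute value. An arbitrary interval consists of at most $4P+3$ unmarked intervals and $4P+2$ marks.
\end{proof}

\section{Removing groups by padding}\label{sec:pad}

We now allow letters to carry annotations from a finite set. The maps $\mu$ and $f$ ignore them. Let $I\subseteq M\setminus\{1\}$ be an ideal, possibly empty. A language $K$ of annotated words is \emph{$I$-tame} if it is star-free and there are $\FO$ formulas which tell, for every finite factor of a word in $K$, whether its type lies in $I$ and, if not, what this type is. The language $\Gamma^\infty$ is $(M\setminus\{1\})$-tame.

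In this section $K$ is $I$-tame with $I\ne\emptyset$. Let $J$ be a maximal $\mathcal J$-class in $I$. Then $I'=I\setminus J$ is an ideal.

\subsection{The padded word}

Let $\alpha\in K$ and let $S$ be a finite set of positions, called \emph{marks}. The maximal factors without marks are the \emph{segments}. An \emph{$I$-factor} is a finite factor whose type is in $I$. It is \emph{minimal} if no proper factor of it is an $I$-factor. The type of a minimal $I$-factor, or of a shortest $I$-prefix, is $\FO$-definable: it is the product of a type outside $I$ and the type of a letter.

A boundary is a \emph{site} if, within its segment, it is immediately preceded by a minimal $I$-factor $s$ and followed by a shortest $I$-prefix $t$, and moreover $\mu(st)\in J$. Then $\mu(s),\mu(t)\in J$, and there is an idempotent $e$ with $e\mathrel{\mathcal L}\mu(s)$ and $e\mathrel{\mathcal R}\mu(t)$. We call it the idempotent of the site. It satisfies
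\[
  \mu(s)e=\mu(s),\qquad e\mu(t)=\mu(t),\qquad e\in M\mu(s)\cap\mu(t)M .
\]

\begin{lemma}\label{lem:sites}
\leavevmode
\begin{enumerate}
\item Let $b$ be the factor between consecutive sites of a segment, with idempotents $e$ and $e'$. Then $e\mu(b)=\mu(b)e'$.
\item Let $b$ be a finite factor of a segment with no site in its interior. In $\FO$ one can tell whether $\mu(b)\in I'$ and, if not, determine $\mu(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s,t$ and $s',t'$ belong to the two sites. Since $bt'$ is an $I$-factor, it has $t$ as a prefix. So $e\mu(bt')=\mu(bt')$, and hence $e\mu(b)e'=\mu(b)e'$. By minimality $s'$ cannot contain $s$, so it is a suffix of $sb$. Thus $\mu(sb)e'=\mu(sb)$, and hence $e\mu(b)e'=e\mu(b)$.

For the second assertion we may assume $\mu(b)\in I$. Write $b=b_1b_2$, where $b_1$ is the shortest $I$-prefix. If $\mu(b_2)\notin I$, we know both types. Otherwise $\mu(b)\in I'$. Indeed, $b_1$ ends with a minimal $I$-factor and $b_2$ has an $I$-prefix, so $\mu(b)\in J$ would make the boundary between them a site.
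\end{proof}

If there are sites at all, fix an idempotent $e_0\in J$. For every idempotent $e\in J$ choose $\lambda_e\in eMe_0$ and $\kappa_e\in e_0Me$ with $\lambda_e\kappa_e=e$ and $\kappa_e\lambda_e=e_0$. To each site, with idempotent $e$, we assign an element $g$ of the group $\mathcal H$-class of $e$.

Suppose that the segment has a next site, with idempotent $e'$, and that the factor $b$ between the two satisfies $e\mu(b)e'\in J$. Then $e\mu(b)e'$ and $\lambda_e\kappa_{e'}$ both lie in the intersection of the $\mathcal R$-class of $e$ and the $\mathcal L$-class of $e'$. The group acts transitively on this intersection from the left. So we can choose $g$, as a fixed function of $e,\mu(b),e'$, with
\begin{equation}\label{eq:norm}
  g\,\mu(b)\,e'=\lambda_e\kappa_{e'} .
\end{equation}
In all other cases let $g=e$.

The pattern $\alpha_S$ arises from $\alpha$ by inserting $[c_g]$ at every site. The sites and the elements $g$ are $\FO$-definable from $S$, by Lemma~\ref{lem:sites}. The word $c_g^{\,n}$ has type $e$ if $n>0$ is divisible by $p$, and it has type $g$ if $n\equiv1\pmod p$. We shall see that the first kind of padding is harmless, whereas the second kind removes the group.

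\begin{lemma}\label{lem:tame}
Let $B\in\N$. Let $K'$ consist of all words $\alpha_S[n]$ with $\alpha\in K$, $|S|\le B$, and $n_j\equiv1\pmod p$, $n_j>p$ for all $j$. Annotate the marks, and annotate each inserted letter with $g$ and with its place in its block or in the initial copy of $c_g$. Then $K'$ is $I'$-tame.
\end{lemma}

\begin{proof}
Formulas about $\alpha$ can be relativized to the original letters. The annotation makes the conditions on the exponents first-order. So $K'$ is star-free.

Since $I'$ is an ideal, we may cut a factor into boundedly many pieces and treat these separately. Marked letters and factors of an inserted word are handled by the annotation. Original factors without an inner site are handled by Lemma~\ref{lem:sites}. It remains to treat a piece of a segment which begins and ends with complete inserted words. Its type is
\[
  g_1\,\mu(b_1)\,g_2\cdots\mu(b_{m-1})\,g_m ,\qquad g_i=e_ig_ie_i,\quad m\ge2 .
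\]
We can test in $\FO$ whether $e_i\mu(b_i)e_{i+1}\notin J$ for some $i$. If so, the type is in $I'$. If not, then by~\eqref{eq:norm} the product telescopes to $\lambda_{e_1}\kappa_{e_m}g_m$.
\end{proof}

\subsection{What padding does to the output}

\begin{lemma}\label{lem:absorb}
Consider a segment padded with exponent $N$. Every prefix and every suffix of it which does not cut through a block has the same type as the corresponding prefix or suffix of the original segment.
\end{lemma}

\begin{proof}
For prefixes use $\mu(s)e=\mu(s)$ and induction from left to right. Suffixes with finitely many sites are symmetric. If a suffix has infinitely many sites, cut it at sites into groups of type $e_j\mu(b_j)\cdots e_l\mu(b_l)$, where $b_j\cdots b_l$ is long enough to contain the factor $t$ of site $j$. By Lemma~\ref{lem:sites}, such a group has type $e_j\mu(b_j\cdots b_l)=\mu(b_j\cdots b_l)$.
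\end{proof}

By composition, the original positions carry the same labeled nodes in $f(\alpha)$ and in $f(\alpha_S[N])$. We call these nodes \emph{original}, and we call a node \emph{marked} if its origin is in $S$. An original node compares with a marked node in the same way in both outputs. Among marked nodes, the successor relation and being first or last are preserved as well. Two unmarked original nodes, however, may change their order. This is the reason for having marks.

Let $D=3kN\ell$. For a rational number $x$, let $S_x$ be the set of origins of those nodes of $f(\alpha)$ whose offset differs from $x$ by at most $D+P+1$.

\begin{lemma}\label{lem:local}
Let $z$ be a rigid node of $f(\alpha_S[N])$.
\begin{enumerate}
\item If $z$ is marked, then $\rho(z)$ is the offset of $z$ in $f(\alpha)$.
\item If $S\supseteq S_{\rho(z)}$, then $z$ is marked and has the same window in $f(\alpha)$.
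\end{enumerate}
\end{lemma}

\begin{proof}
Let $x'$ be the number of original nodes before $z$. Call a site $j$ \emph{uniform} if each of its $N/p$ blocks carries exactly $a_j(z)$ nodes before $z$. Uniform sites contribute nothing to $\rho(z)-x'$, and any other site contributes at most $kN\ell$ in absolute value.

If $z$ is marked, all sites are uniform by Lemma~\ref{lem:absorb}, and $x'$ is the offset of $z$ in $f(\alpha)$. This is the first assertion.

In general, let site $j$ with idempotent $e$ lie to the left of the origin of $z$, and suppose that another complete site lies in between. The factor $y$ from the end of site $j$ to the origin of $z$ satisfies $e\mu(y)=\mu(y)$. This follows from Lemma~\ref{lem:sites} if the segment of $j$ has a next site. Otherwise $y$ contains the whole rest of that segment, and hence the factor $t$ of site $j$. By Lemma~\ref{lem:absorb}, all blocks of site $j$ also have the same type to their left. So $j$ is uniform by composition. Sites to the right are symmetric. Thus at most three sites are not uniform, and $|\rho(z)-x'|\le D$.

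Now let $S\supseteq S_{\rho(z)}$. The output $f(\alpha)$ is nonempty, since it is empty only if the padded output is. Its nodes with offsets $x'-1$ and $x'$ are marked, as far as they exist. In the padded output they are still consecutive, and they have $x'-1$ and $x'$ original nodes before them. If only one of them exists, it is still the first or the last node. Since exactly $x'$ original nodes precede $z$, the node with offset $x'$ exists and equals $z$. All nodes of its window in $f(\alpha)$ are marked, so the window is preserved.
\end{proof}

\section{First-order names for output positions}\label{sec:names}

A \emph{naming} for a star-free language $K$ consists of an $\FO$-definable set of tagged tuples $\nu$, the \emph{names}, and an $\MSO$-definable map $\nu\mapsto z(\nu)$. For all $\alpha\in K$ we require the following.
\begin{itemize}
\item The map sends the names onto the rigid nodes of $f(\alpha)$.
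\item The window of $z(\nu)$ is an $\FO$-definable function of $\nu$.
\item The offset $|z(\nu)|$ is an $\FO$-linear function of $\nu$.
\end{itemize}
The map itself need not be first-order, so the origins of $T$ are not preserved.

\begin{proposition}\label{prop:names}
If $T$ is stable, then every $I$-tame language $K$ has a naming.
\end{proposition}

\begin{proof}
We use induction on $|I|$.

\emph{The case $I=\emptyset$.} The types of finite factors are given by $\FO$ formulas. Let $\beta$ be an infinite suffix, preceded by $u$. By Ramsey's theorem, $\beta\in[s][e]^\omega$ for some $\FO$-types with $se=s$ and $e^2=e$. By composition, the values which the formulas assign to the factors of this factorization depend only on $s$, $e$, and the $\FO$-type of $u$. So these three data determine $\mu(\beta)$. As $[s][e]^\omega$ is star-free, $\mu(\beta)$ is $\FO$-definable too. Hence, on $K$, the formulas of $T$ can be replaced by $\FO$ formulas. The rigid nodes serve as their own names.

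Now let $I\ne\emptyset$, and use the notation of Section~\ref{sec:pad}. Put $B=2(D+P+1)+1$, so that $|S_x|\le B$ for all $x$. Let $K'$ be the language of Lemma~\ref{lem:tame} for $2B$ marks. By induction it has a naming $\nu\mapsto z'(\nu)$.

\emph{Reduced offsets are $\FO$-linear.} Take types of a rank suitable for this naming. Choose $r$ such that, for every annotated block $v$, the word $v^r$ has an idempotent $\MSO$-type and the same $\FO$-type as $v^{r+1}$. Choose a multiple $N'\ge N$ of $p$ so large that, for every name $\nu$ in $\alpha_S[N'+1]$, every site has $2r+1$ consecutive central blocks containing no position of $\nu$.

Insert $r$ more blocks into the first such stretch of site $j$. The word stays in $K'$, and by composition $\nu$ remains a name of the same node $z'(\nu)$. By Lemma~\ref{lem:ident}, the offset grows by $r\,a_j(z'(\nu))$. By $\FO$-linearity, it grows by $r$ times the weight of the middle block of the stretch. So this weight equals the slope $a_j(z'(\nu))$, and the slopes are $\FO$-definable from $\nu$. Consequently $\rho(z'(\nu))$ is $\FO$-linear.

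\emph{Candidates.} A \emph{candidate} is a pair $(S,\nu)$, where $|S|\le2B$ and $\nu$ is a name in $\alpha_S[N'+1]$. This word arises from $\alpha$ by inserting words of bounded length at $\FO$-definable places. So the candidates form an $\FO$-definable set of tagged tuples of $\alpha$.

By Lemma~\ref{lem:ident}, $z'(\nu)$ is also a rigid node of $f(\alpha_S[N+1])$. By stability it has a partner $\xi(S,\nu)$ in $f(\alpha_S[N])$. The map $\xi$ is $\MSO$-definable, and for fixed $S$ it is onto the rigid nodes. Partners have the same window and the same reduced offset. Hence the window of $\xi(S,\nu)$ is $\FO$-definable, and its reduced offset $\rho(S,\nu)$ is $\FO$-linear.

Consider the pairs of candidates $(S,\nu)$, $(S',\nu')$ such that $S\subseteq S'$ and such that $\xi(S,\nu)$ and $\xi(S',\nu')$ are the same node with origin in $S$. These pairs form a regular set, and on this set $\rho(S,\nu)=\rho(S',\nu')$ by Lemma~\ref{lem:local}. By Lemma~\ref{lem:lin}, there is an $\FO$ formula $E$ which holds for all these pairs and implies $\rho(S,\nu)=\rho(S',\nu')$.

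\emph{Names.} The names for $K$ are the candidates $(S,\nu)$ with $|S|\le B$ which pass the following first-order test:
\begin{quote}
For every $S'\supseteq S$ with $|S'\setminus S|\le B$, there is a candidate $(S',\nu')$ with the same window such that $E$ holds for $(S,\nu)$ and $(S',\nu')$.
\end{quote}

Let $(S,\nu)$ pass the test, and put $x=\rho(S,\nu)$. Take $S'=S\cup S_x$. The corresponding node $\xi(S',\nu')$ has reduced offset $x$. By Lemma~\ref{lem:local} it is the node of $f(\alpha)$ with offset $x$, and it has the same window there. In particular it is rigid. We let $z(S,\nu)$ be this node. Its window is $\FO$-definable and its offset is $\FO$-linear.

This map is $\MSO$-definable. Indeed, $z(S,\nu)=z$ holds if and only if there is a candidate $(S',\nu')$, related to $(S,\nu)$ by $E$, such that $\xi(S',\nu')=z$ and the origin of $z$ is in $S'$. One direction was just shown, and the other is the first assertion of Lemma~\ref{lem:local}.

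Finally, let $z$ be any rigid node of $f(\alpha)$, and put $S=S_{|z|}$. For every $S'\supseteq S$, the node $z$ keeps its window in $f(\alpha_{S'}[N])$. So if $|S'|\le 2B$, then $z=\xi(S',\nu')$ for some $\nu'$. In particular $z=\xi(S,\nu)$ for some $\nu$. By the choice of $E$, the candidate $(S,\nu)$ passes the test, and it names $z$.
\end{proof}

\begin{proposition}\label{prop:fo}
If $\Gamma^\infty$ has a naming, then $f$ is $\FO$-definable.
\end{proposition}

\begin{proof}
The pairs of names with $|z(\nu)|\le|z(\nu')|$ form a regular set. Apply Lemma~\ref{lem:lin} to the difference of the two offsets. It shows that this relation is $\FO$-definable. In the same way, so is the relation $|z(\nu')|=|z(\nu)|+1$. We keep only the lexicographically least name of each rigid node.

The first position of a nonempty output is rigid. Cut the output before every rigid position. Let $t<t'$ be the offsets of consecutive rigid positions, with names $\nu$ and $\nu'$. If $t'=t+1$, the piece between them is one letter, which is known from the window.

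Otherwise all windows strictly between $t$ and $t'$ have a period of at most $P$, and adjacent windows overlap in $2P$ letters. By the theorem of Fine and Wilf, the factor from offset $t+1-P$ to offset $t'-1+P$ has a least period $q\le P$, and $q$ is the least period of its first $2P$ letters. Hence the piece is $y^my'$, where $y$ is primitive of length $q$ and $y'$ is a proper prefix of $y$. The window at $t$ determines $y$. The window at $t'$ shows which conjugate of $y$ starts there, and so it determines $y'$. For fixed $y$ and $y'$, the number
\[
  m=(t'-t-|y'|)/q
\]
is an $\FO$-linear function of $(\nu,\nu')$ with values in $\N$. Lemma~\ref{lem:lin} provides an $\FO$-definable set of $m$ tagged positions. Each of them produces one copy of $y$, and $(\nu,\nu')$ itself produces $y'$. The last position of a finite output is rigid and is produced by its name.

All letters of finite pieces are now represented by tagged tuples, with $\FO$-definable labels and order. Their offsets are distinct and bounded by the $\FO$-linear function $t'$, or by $t$ for a last letter. By Lemma~\ref{lem:dim} we can replace the tuples by tagged positions.

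An infinite piece occurs only if there is a last rigid position and its window shows that the output continues. Then the input is infinite and the piece is $y^\omega$, with $y$ known from this window. We append one copy of $y$ for every input position.
\end{proof}

\section{The characterization}

\begin{theorem}\label{thm:main}
Let $f:\Gamma^\infty\to\Delta^\infty$ be defined by an $\MSO$ transduction $T$. The following assertions are equivalent:
\begin{enumerate}
\item $f$ is $\FO$-definable.
\item $f$ is affine.
\item $T$ is stable.
\end{enumerate}
\end{theorem}

\begin{proof}
``1 $\Rightarrow$ 2'': The monoid of $\FO$-types is aperiodic. So Lemma~\ref{lem:pump} applies to an $\FO$ transduction for $f$ and to the patterns $u[v]\alpha$ and $u([v]w)^\omega$, for every nonempty word $v$.

``2 $\Rightarrow$ 3'': This is Proposition~\ref{prop:stable}.

``3 $\Rightarrow$ 1'': The language $\Gamma^\infty$ is $(M\setminus\{1\})$-tame. It has a naming by Proposition~\ref{prop:names}, and Proposition~\ref{prop:fo} yields the claim.
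\end{proof}

\begin{corollary}\label{cor:dec}
It is decidable whether a regular function on finite and infinite words is $\FO$-definable. If it is, then an $\FO$ transduction for it can be computed.
\end{corollary}

\begin{proof}
Stability is the validity of a computable $\MSO$ sentence. All constructions in Sections~\ref{sec:lin} to~\ref{sec:names} are effective.
\end{proof}

\begin{remark}
A partial function with an $\MSO$-definable domain is $\FO$-definable if and only if its domain is star-free and its extension by the empty output is $\FO$-definable. Hence Corollary~\ref{cor:dec} covers partial functions, and in particular functions on $\Gamma^*$ or on $\Gamma^\omega$ alone. By the effective translations in~\cite{eh,ac,aft}, the function may also be given by a two-way or a streaming transducer.
\end{remark}

\section{Summary}

Table~\ref{tab} places the result among the earlier characterizations. For the characteristic function of a language, an affine sequence of outputs is just an eventually constant one. The two kinds of sequences in our definition then correspond to the two kinds of contexts in the syntactic congruence of~\cite{dk}, and affinity becomes aperiodicity of the syntactic monoid.

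\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Objects} & \textbf{Criterion for $\FO$} & \\
\midrule
regular languages & aperiodic syntactic monoid & \cite{sch,mp,tho,per}\\
rational functions (order-preserving) & aperiodic canonical bimachine & \cite{fgl,fglm}\\
regular functions with origins & aperiodic syntactic monoid & \cite{boj}\\
regular functions & affine & Thm.~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Effective characterizations of first-order definability}\label{tab}
\end{table}

\section{Outlook and open problems}

We have made no attempt to determine the complexity of the problem or the size of the resulting transduction. It is also natural to ask for fragments. No topological condition is needed for full first-order logic, but the results of~\cite{dk} suggest that one will be needed for transductions based on $\FO^2$ or $\Sigma_2$ over infinite words. Finally, our proof uses linear growth both in the pumping lemma and in the counting of periodic factors. We do not know whether first-order definability is decidable for polyregular functions.

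\end{document}
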